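\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Dividing the surface of a convex body]{On the division of the surface of a convex body by the hyperplanes through a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every half-space containing the center of mass of the boundary of a convex body in $\R^n$ cuts off a body whose surface area is at least $(1-\frac1n)^{n-1}$ times the original one. No other choice of the point gives a better constant. This answers a question raised by Gr\"unbaum in 1960. We also find the sharp constant for the $j$-th intrinsic volume and the $k$-th curvature centroid whenever $j\le k$. If the area of the cut itself is not counted, we show that the best constant is $\frac{3-\sqrt5}{2}$ on the plane and is at least $\frac29$ in every dimension.
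\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a convex body, and let $c(\Omega)$ and $c(\partial\Omega)$ be the centers of mass of $\Omega$ and of its boundary. Is there a point such that every half-space containing it captures a fixed share of the surface of $\Omega$, and how large can this share be made?

For the volume, the answer is Gr\"unbaum's inequality \cite{G}: the point is $c(\Omega)$ and the share is $(\frac n{n+1})^n$. In the remarks closing that paper, Gr\"unbaum asked for the surface area analogue, which was unknown even for $n=2$. The question has two readings, because the flat face created by the cut may or may not be counted. We treat both. Below, $H$ is a closed half-space and $|\cdot|$ is the volume of the appropriate dimension.

When the flat face is counted, we obtain a complete answer:
\begin{equation}\label{surf}
|\partial(\Omega\cap H)|\ge\Bigl(1-\frac1n\Bigr)^{n-1}|\partial\Omega|\qquad\text{whenever } c(\partial\Omega)\in H.
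\end{equation}
This is a special case of an inequality for the intrinsic volumes $V_j$. Let $c_k(\Omega)$ be the center of mass of the $k$-th curvature measure of $\Omega$, so that $c_n(\Omega)=c(\Omega)$ and $c_{n-1}(\Omega)=c(\partial\Omega)$. We prove that for all $1\le j\le k\le n$,
\begin{equation}\label{main}
V_j(\Omega\cap H)\ge\Bigl(\frac j{k+1}\Bigr)^{j}V_j(\Omega)\qquad\text{whenever } c_k(\Omega)\in H.
\end{equation}
All these constants are sharp. For $j=k$, and in particular in (\ref{surf}), they remain sharp even if the point may be chosen freely.

For the other reading, let $\sigma_n$ be the largest number such that every convex body $\Omega\subset\R^n$ has a point $z$ with $|\partial\Omega\cap H|\ge\sigma_n|\partial\Omega|$ for all $H\ni z$. The only earlier lower bound that we know is $\sigma_n\ge\frac1{n+1}$, which holds for arbitrary measures \cite{N}, \cite{R}. We prove that every planar convex body has a point $z$ for which
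\begin{equation}\label{plane}
|\partial\Omega\cap H|\ge\frac{3-\sqrt5}{2}\,|\partial\Omega|\qquad\text{whenever } z\in H,
\end{equation}
and this constant is sharp too. In every dimension we show that
\begin{equation}\label{free}
|\partial\Omega\cap H|\ge\frac29\,|\partial\Omega|\qquad\text{whenever } c(\partial\Omega)\in H.
\end{equation}
Together with the examples below, this gives $\frac29\le\sigma_n\le\sigma_2=\frac{3-\sqrt5}2$. We do not determine the exact value of $\sigma_n$ for $n\ge3$.

Our starting point is the paper of Nazarov, Ryabogin, and Yaskin \cite{NRY} on the distance between $c(\Omega)$ and $c(\partial\Omega)$ on the plane. We borrow from it the idea of locating $c(\partial\Omega)$ by means of the concavity of the perimeter of a truncated body. This idea alone leads quickly to (\ref{surf}). For $j<k$ in (\ref{main}) we also use Newton--Okounkov bodies, and (\ref{plane}) needs a separate argument, since neither center of mass can serve as $z$.

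\section{Examples}\label{examples}

Recall that the curvature measure $\Phi_k(K,\cdot)$ of a compact convex set $K$ is a non-negative measure on $K$ of total mass $V_k(K)$. It is weakly continuous in $K$, and its restriction to an open set $U$ depends only on $K\cap U$. If $\dim K=k$, it is the Lebesgue measure on $K$. For a convex body, $2\Phi_{n-1}$ is the surface measure on the boundary. See \cite[Section 4.2]{S}.

Consider the simplex and the half-space
$$
T_\varepsilon=\mathrm{conv}(0,e_1,\dots,e_j,\varepsilon e_{j+1},\dots,\varepsilon e_k),\qquad
H=\Bigl\{x_1+\dots+x_j\le\frac j{k+1}\Bigr\}.
$$
For $\varepsilon>0$, the point $c_k(T_\varepsilon)$ is the average of the vertices, so it lies on $\partial H$. As $\varepsilon\to0$, we have $T_\varepsilon\to T_0$ and $T_\varepsilon\cap H\to\frac j{k+1}T_0$. Passing to a sufficiently small neighborhood of $T_\varepsilon$ and shifting $H$ slightly, we see that (\ref{main}) is sharp.

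Now let $j=k$ and put $x_0=1-x_1-\dots-x_k$. The half-spaces $\{x_i\ge\frac1{k+1}\}$, $0\le i\le k$, cover $\R^n$, and each of them cuts off a homothetic copy of the simplex with ratio $\frac k{k+1}$. Every point lies in one of them, so no choice of the point improves the constant. For $k=n-1$, the areas of the flat faces tend to $0$ as the neighborhood shrinks, so we also get $\sigma_n\le(1-\frac1n)^{n-1}$.

For the rest of the paper, put
$$
\tau=\frac{\sqrt5-1}2,\qquad \sigma=\tau^2=1-\tau=\frac{3-\sqrt5}2,\qquad \delta=\tau^3=1-2\sigma.
$$
Take an isosceles triangle with a very short base. Choose affine coordinates in which its apex is $(0,0)$ and its other vertices are $(1,0)$ and $(0,1)$. Since $\frac{2\delta}{1+\delta}=\sigma$, the half-planes
$$
\{x+\delta y\ge\delta\},\qquad\{\delta x+y\ge\delta\},\qquad\{x+y\le\sigma\}
$$
cover the plane. Each of the first two contains the share $2\sigma$ of one leg and a single point of the other. The third contains the share $\sigma$ of both legs. Letting the base shrink, we obtain $\sigma_2\le\sigma$. Long prisms over convex bodies show that $\sigma_{n+1}\le\sigma_n$.

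\section{Outline of the proof of the lower bounds}\label{outline}

In (\ref{main}) and (\ref{free}) we may assume that the center in question is the origin and that $H=\{x_1\ge0\}$. Put
$$
\Omega_t=\Omega\cap\{x_1\ge t\},\qquad \omega=\max_\Omega x_1\ge0,
$$
with the convention $V_j(\varnothing)=0$. For $\rho\in[0,1]$, let
$$
F_{j,k}(\rho)=\frac{\int_0^\rho s^{j-1}(1-s)^{k-j}\,ds}{\int_0^1 s^{j-1}(1-s)^{k-j}\,ds},
\qquad\text{so that}\qquad \int_0^1F_{j,k}(\rho)\,d\rho=1-\frac j{k+1}.
$$

The position of $c_k(\Omega)$ is controlled by the function $V_k(\Omega_t)$, whereas (\ref{main}) concerns $V_j(\Omega_t)$. To pass from one to the other, we will show that any two convex bodies $L\subset K$ in $\R^n$ satisfy
\begin{equation}\label{compare}
\frac{V_k(L)}{V_k(K)}\le F_{j,k}(\rho),\qquad\text{where}\quad\rho=\Bigl(\frac{V_j(L)}{V_j(K)}\Bigr)^{1/j}.
\end{equation}
For $j=k$ this is an identity, so a reader interested only in (\ref{surf}) needs just Lemmas \ref{local} and \ref{concave} and the second half of Section \ref{secmain}. For $j<k$, we prove (\ref{compare}) for volumes of projections (Lemma \ref{proj}) and then realize mixed volumes as such volumes (Lemma \ref{transfer}).

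By Helly's theorem, (\ref{plane}) reduces to the statement that three open half-planes, each containing the share $\sigma$ of the boundary, cannot cover $\Omega$. If they did, the affine functions defining them could be chosen to have a positive sum. Lemma \ref{depth} says that if such a function rises quickly at both ends of its arc, then it is very negative at the points well outside the arc. This forces the other two functions to be large, and Lemma \ref{algebra} turns that into a contradiction.

Inequality (\ref{free}) is obtained in Section \ref{secfree} by a variation of the proof of (\ref{surf}).

\section{Six lemmas}

\begin{lemma}\label{local}
For every $t$, we have $\Phi_k(\Omega,\{x_1>t\})\le V_k(\Omega_t)$.
\end{lemma}

\begin{proof}
The sets $\Omega$ and $\Omega_t$ coincide in the open half-space $\{x_1>t\}$, and hence so do their curvature measures. The right-hand side is the total mass of $\Phi_k(\Omega_t,\cdot)$.
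\end{proof}

\begin{lemma}\label{concave}
The function $V_j(\Omega_t)^{1/j}$ is concave on $(-\infty,\omega]$.
\end{lemma}

\begin{proof}
For $\lambda\in[0,1]$, we have $(1-\lambda)\Omega_s+\lambda\Omega_t\subset\Omega_{(1-\lambda)s+\lambda t}$. The functional $V_j^{1/j}$ is monotone, and it is concave under Minkowski addition by the general Brunn--Minkowski theorem \cite[Section 7.4]{S}.
\end{proof}

The next lemma uses the comparison with a cone familiar from Berwald's inequality \cite{B}.

\begin{lemma}\label{proj}
Let $1\le j<k$, let $L\subset K$ be convex bodies in $\R^k$, and let $\pi$ be the orthogonal projection onto a $j$-dimensional subspace. If $|\pi L|=\rho^j|\pi K|$, then $|L|\le F_{j,k}(\rho)|K|$.
\end{lemma}

\begin{proof}
We may assume that $\rho<1$. By Brunn's theorem, the function $g(y)=|K\cap\pi^{-1}(y)|^{1/(k-j)}$ is concave on $\pi K$. Schwarz symmetrization of the region under its graph shows that its symmetric decreasing rearrangement is concave too. Write this rearrangement as $g^*(s)$, where $s\in[0,1]$ is the radius divided by the radius of the ball of volume $|\pi K|$. Then
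$$
\frac{|L|}{|K|}\le\frac{\int_{\pi L}g^{k-j}}{\int_{\pi K}g^{k-j}}
\le\frac{\int_0^\rho s^{j-1}g^*(s)^{k-j}\,ds}{\int_0^1s^{j-1}g^*(s)^{k-j}\,ds}.
$$
Put $C=g^*(\rho)/(1-\rho)>0$. Since $g^*$ is concave and non-negative, $g^*(s)\le C(1-s)$ for $s\le\rho$ and $g^*(s)\ge C(1-s)$ for $s\ge\rho$. So the last ratio can only increase when $g^*(s)$ is replaced by $C(1-s)$.
\end{proof}

Write $V(K[i],M[n-i])$ for the mixed volume of $i$ copies of $K$ and $n-i$ copies of $M$. The bodies in the following lemma are the Newton--Okounkov bodies of \cite{LM} and \cite{KK}. Their use for turning inequalities about projections into inequalities about intersection numbers is due to Jiang and Li \cite{JL}; see also \cite{W}.

\begin{lemma}\label{transfer}
Let $L\subset K$ and $M$ be $n$-dimensional lattice polytopes in $\R^n$ with the same normal fan, and assume that this fan is smooth. Then there are convex bodies $L_i\subset K_i$ in $\R^i$, $1\le i\le n$, such that
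$$
|K_i|=\frac{n!}{i!}V(K[i],M[n-i]),\qquad |L_i|=\frac{n!}{i!}V(L[i],M[n-i]),
$$
and, for $i\ge2$, deleting the first coordinate maps $K_i$ onto $K_{i-1}$ and $L_i$ onto $L_{i-1}$.
\end{lemma}

\begin{proof}
Let $Y_n$ be the smooth complex projective toric variety of the fan. The three polytopes define very ample torus-invariant divisors $D_K$, $D_L$, $D_M$ on $Y_n$. Their intersection numbers are
$$
D_K^i\cdot D_M^{n-i}=n!\,V(K[i],M[n-i]),
$$
and similarly for $L$; see \cite[Sections 3.4 and 5.4]{F}. Since $L\subset K$, the divisor $D_K-D_L$ is effective. Its support does not meet the open torus.

By Bertini's theorem, there are smooth irreducible varieties $Y_n\supset Y_{n-1}\supset\dots\supset Y_1$, all meeting the torus, such that $Y_{i-1}$ is the zero divisor of a section $h_i$ of $D_M$ on $Y_i$. Fix a point $y\in Y_1$ in the torus.

For a non-zero section $s$ of a line bundle on $Y_i$, define $\nu_i(s)\in\mathbb Z^i$ as follows. Let $\nu_1(s)$ be the order of vanishing of $s$ at $y$. For $i\ge2$, let $a$ be the order of vanishing of $s$ along $Y_{i-1}$ and put
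$$
\nu_i(s)=\bigl(a,\ \nu_{i-1}\bigl((s/h_i^a)|_{Y_{i-1}}\bigr)\bigr).
$$
Then $\nu_i(ss')=\nu_i(s)+\nu_i(s')$, and $\nu_i(s)=0$ if $s(y)\ne0$.

For an ample divisor $D$, let $\Delta_i(D)$ be the closed convex hull of the points $\nu_i(s)/m$, where $m\ge1$ and $s$ is a non-zero section of $mD$ on $Y_i$. By \cite[Theorem A]{LM}, this is a convex body in $\R^i$, and
$$
i!\,|\Delta_i(D)|=D^i\cdot Y_i=D^i\cdot D_M^{n-i}.
$$
Thus $K_i=\Delta_i(D_K)$ and $L_i=\Delta_i(D_L)$ have the required volumes. The canonical section of $D_K-D_L$ does not vanish at $y$. Multiplication by its $m$-th power takes sections of $mD_L$ to sections of $mD_K$ and preserves $\nu_i$. Hence $L_i\subset K_i$.

It remains to identify the projection of $\Delta_i(D)$. Choose a section $g$ of $D_M$ with $g(y)\ne0$. If $s$ is a section of $mD$ on $Y_i$ with $\nu_i(s)=(a,v)$, then $(sg^a/h_i^a)|_{Y_{i-1}}$ is a section of $mD$ on $Y_{i-1}$ at which $\nu_{i-1}$ equals $v$. So the projection is contained in $\Delta_{i-1}(D)$. Conversely, let $s$ be a non-zero section of $mD$ on $Y_{i-1}$. By Serre's vanishing theorem, $s^N$ extends to a section of $NmD$ on $Y_i$ when $N$ is large. The value of $\nu_i$ at this extension is $(0,N\nu_{i-1}(s))$, which gives the opposite inclusion.
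\end{proof}

The last two lemmas are needed only for (\ref{plane}).

\begin{lemma}\label{depth}
Let $\Omega$ be a strictly convex planar body of perimeter $1$. Let $f$ be an affine function such that the arc $I=\partial\Omega\cap\{f>0\}$ has length $\sigma$, and let $U$, $U'$ be the endpoints of $I$. Suppose that $A,A'\in I$ and
$$
0<\mu\le\frac{f(A)}{|UA|},\qquad 0<\mu'\le\frac{f(A')}{|U'A'|}.
$$
Let a point $Z$ divide $\partial\Omega\setminus I$ into arcs $UZ$ and $U'Z$ of lengths $l,l'\ge\delta$. Then there are $a,a'\ge0$ with $a+a'=\frac\delta2$ such that
\begin{equation}\label{depthineq}
-f(Z)\ge2a(l'-a')\mu+2a'(l-a)\mu'.
\end{equation}
\end{lemma}

\begin{proof}
The coefficients of $\mu$ and $\mu'$ in (\ref{depthineq}) are non-negative, so we may assume that $\mu=f(A)/|UA|$ and $\mu'=f(A')/|U'A'|$. Since $l+l'=1-\sigma$, we have $l,l'\le\sigma<\frac12$. For $a'=0$ and for $a=0$, the right-hand side of (\ref{depthineq}) equals $\delta l'\mu$ and $\delta l\mu'$ respectively. Hence we are done as soon as
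\begin{equation}\label{easy}
-f(Z)\ge\frac\delta2\min(\mu,\mu').
\end{equation}

Let $R$ be the ray continuing the chord $AU$ beyond $U$, and let $R'$ continue $A'U'$ beyond $U'$. The function $-f$ grows along these rays at the rates $\mu$ and $\mu'$. The lines $UU'$, $AU$, and $A'U'$ bound three half-planes containing $\partial\Omega\setminus I$. Let $D$ be their intersection. Its boundary lies in $R\cup[U,U']\cup R'$, and $Z$ is an interior point of $D$. A support line to $\Omega$ at $Z$ misses $[U,U']$. Therefore it intersects $D$ either in a ray starting on $R\cup R'$, or in a segment joining $R$ to $R'$.

In the first case, suppose that the ray starts at $W'\in R'$, say. Its unit direction vector is a non-negative combination of those of $R$ and $R'$, and the coefficients add up to at least $1$. So $-f$ grows along it at a rate at least $\min(\mu,\mu')$. The convex arc $U'Z$ lies in the triangle $U'W'Z$, whence $|U'W'|+|W'Z|\ge l'\ge\delta$, and (\ref{easy}) follows.

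In the second case, let $W\in R$ and $W'\in R'$ be the endpoints of the segment, and put $s=|UW|$, $s'=|U'W'|$. Comparing the two arcs with the triangles containing them and using $|UU'|\le\sigma$, we get
$$
|WZ|\ge l-s,\qquad |W'Z|\ge l'-s',\qquad |WW'|\le\sigma+s+s'.
$$
In particular, $s+s'\ge\frac\delta2$. We have $-f(W)=s\mu$ and $-f(W')=s'\mu'$, and by symmetry we may assume that $s'\mu'\le s\mu$. If $s'\ge\frac\delta2$, then (\ref{easy}) holds again. Otherwise $l'-s'>0$ and
$$
-f(Z)=s'\mu'+\frac{|W'Z|}{|WW'|}(s\mu-s'\mu')\ge s'\mu'+(l'-s')\frac{s\mu-s'\mu'}{\sigma+s+s'}.
$$
The last fraction is an increasing function of $s\ge0$. Put $a'=s'$ and replace $s$ by $a=\frac\delta2-s'\le s$. The denominator becomes $\frac12$, and we arrive at (\ref{depthineq}) because $(l-a)+(l'-a')=\frac12$.
\end{proof}

\begin{lemma}\label{algebra}
Let $p,q\ge0$, $p+q=1$, and let $u,v\ge\tau^2$, $u+v\le2$. Put $\beta=2-u-v$ and $w=\beta+\tau^2$. Then
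$$
\frac{p^2+\tau^2pq}{u}+\frac{q^2+\tau^2pq+\tau\beta q}{v}\ge w.
$$
\end{lemma}

\begin{proof}
By continuity, we may assume that $p,q>0$. Put $x=p/u$ and $y=q/v$. The difference between the two sides is
$$
E=ux^2+vy^2+\tau^2(u+v)xy+\tau\beta y-\beta-\tau^2.
$$
Interchanging $(p,u)$ and $(q,v)$ affects only the term $\tau\beta y$, so it suffices to consider the case $y\le x$.

Fix $x$ and $y$, and let $(u,v)$ move along the line $ux+vy=1$, with $\beta$, $w$, $p=ux$, and $q=vy$ changing accordingly. Then $E$ is an affine function of $(u,v)$. The original point lies between the point where $u=0$ and the point where $v=\tau^2$, so we need to check the sign of $E$ only at those two.

If $u=0$, then $(2-\beta)y=1$, and $x\ge y$ gives
$$
E\ge y\bigl[1+\tau^2+\tau\beta-(2-\beta)(\beta+\tau^2)\bigr]=y(\beta^2-\beta+\tau)>0.
$$

On the way to the point where $v=\tau^2$, the number $u$ increases, while $u+v$ does not, because $y\le x$. So at that point $u>0$, $\beta\ge0$, and $w=2-u$. Write
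$$
E=p^2\Bigl(\frac1u-w\Bigr)+pq\Bigl(\frac{\tau^2}u+1+\frac\beta\tau-2w\Bigr)+q^2\Bigl(\frac{1+\tau\beta}{\tau^2}-w\Bigr).
$$
The first coefficient is non-negative since $\frac1u\ge2-u$. For the same reason, the second is at least $(\tau^2+\frac1\tau-2)w+1-\tau=1-\tau$. The third is positive since $\tau^{-2}>2>w$.
\end{proof}

\section{Proof of inequality (\ref{main})}\label{secmain}

We first prove (\ref{compare}) for $j<k$. If $K$, $L$, $M$ are as in Lemma \ref{transfer}, then $K_j$ and $L_j$ are the projections of $K_k$ and $L_k$ onto a coordinate subspace. So Lemma \ref{proj} yields (\ref{compare}) with $V(\,\cdot\,[i],M[n-i])$ in place of $V_i$ for $i=j,k$.

Now let $L\subset K$ and $M$ be any $n$-dimensional rational polytopes. There is a lattice polytope $N$ whose normal fan is smooth and refines that of $K+L+M$ (toric resolution of singularities, \cite[Theorem 11.1.9]{CLS}). For rational $\varepsilon>0$, the polytopes $K+\varepsilon N$, $L+\varepsilon N$, and $M+\varepsilon N$ satisfy the assumptions of Lemma \ref{transfer} after a common dilation, which does not affect the inequality. By the continuity of mixed volumes, the inequality extends to all rational polytopes, and then to all convex bodies $L\subset K$ and $M$. Taking for $M$ the unit ball, we obtain (\ref{compare}).

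We turn to (\ref{main}), with the normalization of Section \ref{outline}. Put
$$
\rho(t)=\Bigl(\frac{V_j(\Omega_t)}{V_j(\Omega)}\Bigr)^{1/j},\qquad t\le\omega,
$$
and suppose that $\rho(0)<\frac j{k+1}$. Since $\Omega_t\to\Omega_0$ as $t\uparrow0$, we have $\rho(t_0)<\frac j{k+1}$ for some $t_0<0$. By Lemma \ref{concave}, there is an affine function $\lambda\ge\rho$ with $\lambda(t_0)=\rho(t_0)$. As $\rho=1$ near $-\infty$, this function is strictly decreasing, so
$$
\lambda(t)=\frac{b-t}{b-a}\qquad\text{for some } a<b.
$$
Also $\omega\le b$, because $\lambda(\omega)\ge0$.

Let $m=\Phi_k(\Omega,\cdot)/V_k(\Omega)$. This is a probability measure with center of mass at the origin. By Lemma \ref{local} and (\ref{compare}), we have $m\{x_1>t\}\le F_{j,k}(\lambda(t))$ for $t\in[a,b]$; for $t\ge\omega$ the left-hand side is simply $0$. Consequently,
\begin{align*}
0=\int x_1\,dm&\le a+\int_a^b m\{x_1>t\}\,dt\le a+(b-a)\Bigl(1-\frac j{k+1}\Bigr)\\
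&<a+(b-a)(1-\lambda(t_0))=t_0<0.
\end{align*}
This contradiction proves (\ref{main}). The case $j=k=n-1$ is (\ref{surf}).

\section{Proof of inequality (\ref{plane})}

It is enough to consider strictly convex bodies. Indeed, suppose that such bodies converge to $\Omega$ and that their points converge to $z$. Their boundary measures converge weakly, so (\ref{plane}) holds for every closed half-plane with $z$ in its interior. Letting such half-planes decrease to a given $H\ni z$, we get (\ref{plane}) in general.

Let $\Omega$ be strictly convex with $|\partial\Omega|=1$. Consider all open half-planes $\Pi$ with $|\partial\Omega\cap\Pi|=\sigma$. Every closed half-plane containing less than $\sigma$ of the boundary lies in one of them, so any common point of the compact convex sets $\Omega\setminus\Pi$ can be taken as $z$. By Helly's theorem, we have to show that no three such half-planes cover $\Omega$.

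Suppose that $\Pi_i=\{f_i>0\}$, $i=1,2,3$, do cover it, where the $f_i$ are affine. The image of $\Omega$ under $(f_1,f_2,f_3)$ is a compact convex set disjoint from $(-\infty,0]^3$. Strictly separating these two sets, we find a non-negative combination of the $f_i$ that is positive on $\Omega$. A small perturbation makes all its coefficients positive. After rescaling the $f_i$, we thus have
\begin{equation}\label{sum}
f_1+f_2+f_3>0\quad\text{on }\Omega.
\end{equation}

The open arcs $I_i=\partial\Omega\cap\Pi_i$ have the same length $\sigma<\frac12$ and cover $\partial\Omega$. Therefore they have no common point, and each of them has one endpoint in each of the other two. In this section, $(i,j,k)$ stands for a permutation of $(1,2,3)$. Let $b_j>0$ be the length of the arc $I_i\cap I_k$. Then
$$
b_1+b_2+b_3=3\sigma-1=\sigma-\delta=\tau^4.
$$
Denote by $A_{ij}$ the endpoint of $I_k$ that lies in $I_i$. Thus $I_k$ has endpoints $A_{ij}$ and $A_{ji}$, while $I_i\cap I_k$ has endpoints $A_{ij}$ and $A_{kj}$.

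Put $h=\frac\delta2$ and $\gamma=h\tau^2$. Multiplying all three functions by the same positive number and renumbering them, we can ensure that
\begin{equation}\label{normal}
f_i(A_{ij})\ge\frac{b_j}{b_j+\gamma}\quad\text{for all } i\ne j,\qquad f_2(A_{21})=\frac{b_1}{b_1+\gamma}.
\end{equation}

We apply Lemma \ref{depth} to $f=f_1$ with
$$
U=A_{32},\quad A=A_{12},\quad U'=A_{23},\quad A'=A_{13},\quad Z=A_{21}.
$$
Since $|UA|\le b_2$ and $|U'A'|\le b_3$, (\ref{normal}) allows us to take $\mu=\frac1{b_2+\gamma}$ and $\mu'=\frac1{b_3+\gamma}$. The arc $UZ$ is $I_3\setminus I_1$, so
$$
l=\sigma-b_2=\delta+b_1+b_3,\qquad l'=\delta+b_2.
$$
Since $f_3(Z)=0$, (\ref{sum}) gives $f_2(Z)>-f_1(Z)$. Hence, for some $a,a'\ge0$ with $a+a'=h$,
\begin{equation}\label{contra}
\frac{b_1}{b_1+\gamma}>\frac{2a(\delta+b_2-a')}{b_2+\gamma}+\frac{2a'(\delta+b_1+b_3-a)}{b_3+\gamma}.
\end{equation}

Now write
$$
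a=hp,\quad a'=hq,\quad b_2+\gamma=hu,\quad b_3+\gamma=hv,\quad b_1=h\beta,\quad b_1+\gamma=hw.
$$
Then $u+v+\beta=2\tau+2\tau^2=2$, so these numbers satisfy the assumptions of Lemma \ref{algebra}. The left-hand side of (\ref{contra}) is $1-\tau^2/w$, and the right-hand side is
$$
\tau^3\Bigl(1+\frac{p(\tau+p)}u+\frac{q(\tau+q+\beta)}v\Bigr).
$$
Since $\tau(\tau+p)=p+\tau^2q$ and $\tau(\tau+q)=q+\tau^2p$, Lemma \ref{algebra} shows that the latter is at least $\tau^3+\tau^2w$. We conclude that
$$
1>\tau^3+\tau^2\Bigl(w+\frac1w\Bigr)\ge\tau^3+2\tau^2=1,
$$
which is impossible.

\section{Proof of inequality (\ref{free})}\label{secfree}

Let $|\partial\Omega|=1$, $c(\partial\Omega)=0$, and $H=\{x_1\ge0\}$. The origin is an interior point of $\Omega$. Put
$$
P(t)=2V_{n-1}(\Omega_t),\qquad Q(t)=1-2V_{n-1}(\Omega\cap\{x_1\le t\}).
$$
Both functions are non-increasing, with values in $[0,1]$. Let $S(t)=|\partial\Omega\cap\{x_1\ge t\}|$ and $A(t)=|\Omega\cap\{x_1=t\}|$. Except at the two endpoints of the projection of $\Omega$ to the $x_1$-axis, we have $P=S+A$ and $Q=S-A$. In particular, $Q\le P$, and the condition $c(\partial\Omega)=0$ gives
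\begin{equation}\label{balance}
\int_0^\infty(P+Q)\,dt=\int_{-\infty}^0(2-P-Q)\,dt\ge2\int_{-\infty}^0(1-P)\,dt.
\end{equation}

Put $p=P(0)>0$ and $q=Q(0)\in[0,p]$, and suppose that $p+q=2S(0)\le\frac49$. By Lemma \ref{concave}, $P$ is log-concave, so $P(t)\le pe^{-\alpha t}$ for some $\alpha$ and all $t$. Here $\alpha>0$, because $P=1$ near $-\infty$. For $t\ge0$, we also have $Q(t)\le\min(q,pe^{-\alpha t})$. Substituting these bounds and $P\le1$ into (\ref{balance}) and multiplying by $\alpha$, we get
\begin{equation}\label{pq}
p+q+q\ln\frac pq\ge2\varphi(p),\qquad\text{where}\quad\varphi(p)=\ln\frac1p-1+p
$$
and $q\ln\frac pq=0$ if $q=0$.

Since $\ln s\le2+e^{-3}s$ for all $s>0$, the left-hand side of (\ref{pq}) is at most
$$
\frac49(1+e^{-3})+2q<\frac12+2q.
$$
The function $\varphi$ is convex, with $\varphi(\frac49)=0.255\ldots>\frac14$ and $\varphi'(\frac49)=-\frac54$. So the right-hand side is at least $\frac12+\frac52(\frac49-p)\ge\frac12+\frac52q$. This contradiction shows that $S(0)>\frac29$.

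\section{Concluding remarks}

The case $j=k=n$ of (\ref{main}) is Gr\"unbaum's inequality. Taking $k=n$ and compressing $\Omega$ towards a $j$-dimensional subspace, we recover the inequality of Stephen and Zhang for projections \cite{SZ}. The same constant $(\frac j{n+1})^j$ was obtained for sections in \cite{MSZ} and for dual volumes in \cite{SY}. The latter paper also compares the intrinsic volumes of parallel sections. All these results concern the point $c(\Omega)$. The sharp bound for the distance from it to $c(\partial\Omega)$, conjectured in \cite{NRY}, was recently proved in all dimensions in \cite{MRTY}.

Inequality (\ref{compare}) is sharp for every $\rho$, as one sees by taking $K$ close to $T_\varepsilon$ and $L=K\cap\{x_1+\dots+x_j\le\rho\}$. It refines the bound $\binom kj\rho^j$ that follows from the reverse Khovanskii--Teissier inequality \cite{JL}.

The point $z$ in (\ref{plane}) cannot always be one of the two centers of mass. For the thin triangle of Section \ref{examples}, the lines joining $(0,1)$ to $c(\partial\Omega)$ and to $c(\Omega)$ cut off, in the limit, only $\frac13$ and $\frac14$ of the perimeter. It would be interesting to have a formula for $z$.

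Finally, our results show that $\sigma_n$ tends to a limit lying in $[\frac29,\frac1e]$. We do not expect either endpoint to be the true value, and finding $\sigma_n$ for $n\ge3$ remains open.

\end{document}
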